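\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}

\title[Symmetric Powers and Geometric Bombieri--Lang]{Symmetric Powers and the Geometric Bombieri--Lang Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Bombieri--Lang conjecture over function fields of characteristic zero is equivalent to the assertion that the rational curves on a variety of general type are never Zariski dense. Both are equivalent to the boundedness, away from a proper closed subset, of the curves of any given genus on a variety of general type. The assertion about rational curves is part of the geometric Lang conjecture, a proof of which was recently announced. Granting that result, the geometric Bombieri--Lang conjecture holds in every dimension and over every function field of characteristic zero, and the curves of given geometric genus on any surface of general type form a bounded family.
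\end{abstract}
\maketitle

\section{Introduction}

Two groups of conjectures about varieties of general type meet in this paper. The first describes their rational points over function fields, and the second describes their subvarieties. Throughout, $k$ is an algebraically closed field of characteristic zero. The model for the first group is the Mordell conjecture over function fields:

\begin{fact}\label{mg}
(Manin \cite{Man}, Grauert \cite{Gr}) Let $K$ be a finitely generated extension of $k$, and $X$ a smooth projective curve of genus at least $2$ over $K$. If $X(K)$ is infinite, then $X \cong T_{K}$ for a curve $T$ over $k$, and all but finitely many points of $X(K)$ come from $T(k)$.
\end{fact}

The \textit{geometric Bombieri--Lang conjecture} (see \cite{La}, \cite{XY1}) extends this to varieties of general type of any dimension; it is statement (BL) below. It has been proved for varieties with ample cotangent bundle (\cite{No}, \cite{MD}) and for subvarieties of abelian varieties (\cite{Ra}, \cite{Bu}, \cite{Hr}). More recently, Xie and Yuan (\cite{XY1}, \cite{XY2}) proved it for large classes of ramified covers of abelian varieties. The essential difficulty is to bound the heights of the rational points. A closely related problem is to bound the degrees of the curves of a given genus on a variety of general type (see \cite{JK}). Bogomolov (\cite{Bo}) solved this for surfaces with $c_{1}^{2} > c_{2}$.

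In the second group is the \textit{geometric Lang conjecture}: a complex variety of general type has a dense open subset $U$ so that every subvariety meeting $U$ is of general type. A proof has been announced by OpenAI; see \cite[Theorem 3.4]{CFTTWY}, where it is used to construct a new stable field. On its face, this conjecture says nothing about heights. It places no restriction on curves of genus at least $2$, and a rational point over the function field of such a curve is just such a curve in a model. Our main result is that nevertheless, even the part of the conjecture concerning \textit{rational} curves is enough. For $X \subseteq \PP^{m}$ and a morphism $f: C \to X$ from a smooth projective curve, write $\deg f$ for $\deg f^{*}\mathcal{O}(1)$.

\begin{theorem}\label{main}
The following are equivalent.
\begin{itemize}
\item[(R)] For every variety $X$ of general type over $k$, the union of the rational curves on $X$ is not dense.
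\item[(B)] For every projective variety $X \subseteq \PP^{m}$ of general type over $k$ and every $g$, there are a proper closed subset $Z \subset X$ and an integer $N$ so that $\deg f \leq N$ whenever $f: C \to X$ is a morphism from a smooth projective curve of genus at most $g$ with $f(C) \not\subseteq Z$.
\item[(BL)] For every finitely generated extension $K/k$ and every variety $X$ of general type over $K$ with $X(K)$ dense, there are a variety $T$ over $k$ and a birational map $\rho: T_{K} \dashrightarrow X$ over $K$ so that $X(K) \setminus \rho(T(k))$ is not dense.
\end{itemize}
Moreover, if (R) holds over $\mathbb{C}$, then all three statements hold over every $k$.
\end{theorem}

So the whole of the geometric Bombieri--Lang conjecture reduces to the case of constant varieties over $k(t)$. The full geometric Lang conjecture gives the following sharper conclusions.

\begin{corollary}\label{cor}
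Assume the geometric Lang conjecture. Then (B) and (BL) hold, and moreover:
\begin{enumerate}
\item Every projective variety $X$ of general type over $k$ has a dense open subset $U$ so that, for each $g$, the curves of geometric genus at most $g$ meeting $U$ have bounded degree. If $X$ is a surface, all of its curves of geometric genus at most $g$ have bounded degree.
\item Let $K/k$ be finitely generated and $X$ of general type over $K$. There are a dense open subset $U \subseteq X$, finitely many varieties $T_{j}$ over $k$, and rational maps $\rho_{j}: (T_{j})_{K} \dashrightarrow X$, birational onto their images, so that $U(K) \subseteq \bigcup_{j} \rho_{j}(T_{j}(k))$.
\end{enumerate}
\end{corollary}

Theorem \ref{main} is unconditional. The truth of (B) and (BL) themselves rests on the announced proof of the geometric Lang conjecture, which we know only through the account in \cite{CFTTWY} and have not verified. Our bounds are ineffective; in particular, we do not obtain the bound linear in $g$ predicted by the Lang--Vojta conjecture.

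Auxiliary varieties of large dimension have been used before to amplify Lang's conjectures. Caporaso, Harris and Mazur (\cite{CHM}), and Abramovich and Voloch (\cite{AV}), apply the conjectures to \textit{fibered} powers to obtain uniformity statements, and our Lemma \ref{families} is an argument of their kind. We use \textit{symmetric} powers. The closest precedent is the work of Arapura and Archava (\cite{AA}), who compute the Kodaira dimension of symmetric powers and use it to bound from below the genus of a curve through many general points. The new step here is to take symmetric powers of the Zariski closure of an \textit{ultraproduct} of curves. If the degrees are unbounded, this closure has dimension at least $2$, so its symmetric powers remain of general type, while those of the curves are covered by rational curves. The passage from bounded height to constancy follows familiar lines (compare \cite{No}, \cite{Mae}, \cite{XY1}), and we include a proof.

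The paper is organized as follows. In section 2, we collect the facts we need about varieties of general type, and show that (R) holds in families if it holds at all. In section 3, we prove that (R) implies (B). In section 4, we pass to rational points and prove Theorem \ref{main} and Corollary \ref{cor}. The change of ground field is treated in an appendix.

Varieties are integral and quasi-projective, and topological terms refer to the Zariski topology. A variety is \textit{of general type} if it is geometrically integral and a smooth projective model has big canonical bundle; this includes a point. A \textit{rational curve} is a closed subvariety birational to $\PP^{1}$. The image of a set under a rational map means the image of the points at which the map is defined.

\section{Rational curves in families}

We begin with the behavior of general type under covers and fibrations.

\begin{fact}\label{gt}
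The following hold for varieties over $k$.
\begin{enumerate}
\item A generically finite cover of a variety of general type is of general type.
\item Let $X$ be of general type and let $\mathcal{Y} \subseteq X \times S$ be a subvariety dominating both $X$ and $S$. If the generic fiber of $\mathcal{Y} \to S$ is geometrically integral, then it is of general type.
\item (Viehweg \cite{Vi}) If $\mathcal{V} \to S$ is dominant, and both $S$ and the generic fiber are of general type, then so is $\mathcal{V}$.
\end{enumerate}
\end{fact}

Part (1) follows by pulling back pluricanonical forms. Part (2) is a standard consequence of (1) and the easy addition inequality; a proof is given in \cite[Lemma 3.3]{CFTTWY}. Note that by (1), every variety $S$ has a generically finite cover of general type. Indeed, write $k(S)$ as a finite extension of $k(t_{1}, \ldots, t_{r})$ and adjoin square roots of the $t_{i}^{6}-1$. The result is a finite extension of the function field of a product of curves of genus $2$.

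For a projective variety $Y$, let $\Sym^{n}Y = Y^{n}/\mathfrak{S}_{n}$.

\begin{fact}\label{sym}
(Arapura and Archava \cite{AA}) Let $Y$ be a projective variety of general type over an algebraically closed field of characteristic zero, with $\dim Y \geq 2$. Then $\Sym^{n} Y$ is of general type for every $n \geq 1$.
\end{fact}

We recall the reason, since the hypothesis on the dimension is what drives our argument. We may assume $Y$ is smooth, of dimension $d \geq 2$. The map $Y^{n} \to \Sym^{n}Y$ is \'etale in codimension one, so the canonical class of the quotient is big. At a fixed point of a permutation, each cycle of length $\ell$ contributes $d(\ell-1)/2$ to the age. So every nontrivial permutation has age at least $1$, and the quotient has canonical singularities by the Reid--Tai criterion.

Whether the rational curves on a variety have dense union depends only on its birational class, since we may discard the curves missing a given dense open set. The next lemma makes (R) uniform.

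\begin{lemma}\label{families}
Assume (R). Let $\mathcal{V} \to S$ be a dominant morphism of varieties over $k$ whose generic fiber is of general type. Then some proper closed subset of $\mathcal{V}$ contains every rational curve lying in a fiber $\mathcal{V}_{s}$, $s \in S(k)$.
\end{lemma}

\begin{proof}
We are free to shrink $S$, so we may assume there is a finite \'etale cover $S' \to S$ with $S'$ of general type. Let $\mathcal{V}' = \mathcal{V} \times_{S} S'$. It is finite \'etale over $\mathcal{V}$, so it is reduced and all of its components dominate $S'$. Its generic fiber over $S'$ is integral. So $\mathcal{V}'$ is a variety, and it is of general type by Fact \ref{gt}(3).

By (R), the rational curves on $\mathcal{V}'$ lie in a proper closed subset $W'$. A rational curve in $\mathcal{V}_{s}$ lifts isomorphically to the fiber of $\mathcal{V}'$ over any preimage of $s$. So it lies in the image of $W'$, which is a proper closed subset of $\mathcal{V}$ because $\mathcal{V}' \to \mathcal{V}$ is finite.
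\end{proof}

\section{Curves of bounded genus}

This section contains the main step of the proof.

\begin{proposition}\label{bounded}
(R) implies (B).
\end{proposition}

\begin{proof}
Assume (R), and suppose that (B) fails for $X \subseteq \PP^{m}$ and $g$. Let $I$ be the set of pairs $(Z, N)$, where $Z$ is a proper closed subset of $X$ and $N \in \mathbb{N}$, ordered coordinatewise. As $X$ is irreducible, $I$ is directed. Fix an ultrafilter on $I$ containing every set $\{j : j \geq i\}$; ``almost all'' refers to this ultrafilter.

For $i = (Z, N)$, choose a smooth projective curve $C_{i}$ of genus at most $g$ and a morphism $f_{i}: C_{i} \to X$ with $\deg f_{i} > N$, whose image $\Gamma_{i}$ is not contained in $Z$. Each $\Gamma_{i}$ is an irreducible curve, and:
\begin{itemize}
\item[(a)] for every $N$, $\deg f_{i} > N$ for almost all $i$;
\item[(b)] for every proper closed $Z \subset X$, $\Gamma_{i} \not\subseteq Z$ for almost all $i$.
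\end{itemize}

Let $k^{*}$ be the ultrapower of $k$, an algebraically closed extension of $k$. Let $\Gamma^{*} \subseteq X(k^{*})$ be the ultraproduct of the sets $\Gamma_{i}(k)$, and let $Y$ be its Zariski closure in $X_{k^{*}}$, with the reduced structure.

\begin{claim}
$Y$ is irreducible.
\end{claim}

\begin{proof}
A form $F$ over $k^{*}$ is represented by forms $F_{i}$ over $k$, all of the same degree. It vanishes on $\Gamma^{*}$ if and only if $F_{i}$ vanishes on $\Gamma_{i}$ for almost all $i$. Indeed, if the latter fails, choosing for almost all $i$ a point of $\Gamma_{i}$ where $F_{i} \neq 0$ gives a point of $\Gamma^{*}$ where $F \neq 0$. Now suppose $FG$ vanishes on $\Gamma^{*}$. Then for almost all $i$, one of $F_{i}, G_{i}$ vanishes on the irreducible curve $\Gamma_{i}$. So one of $F, G$ vanishes on $\Gamma^{*}$.
\end{proof}

We spread $Y$ out to a family over $k$. Let $A \subseteq k^{*}$ be a finitely generated $k$-algebra containing the coefficients of a set of generators of the ideal of $Y$, and let $S = \operatorname{Spec} A$. Then $Y$ descends to a geometrically integral subvariety of $X_{k(S)}$. Let $\mathcal{Y} \subseteq X \times S$ be its closure, so that $Y = \mathcal{Y} \times_{S} \operatorname{Spec} k^{*}$. After localizing $A$, we may assume $\mathcal{Y} \to S$ is flat with geometrically integral fibers.

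The inclusion $A \subseteq k^{*}$ is a point of $S(k^{*})$, represented by points $s_{i} \in S(k)$. Since it lies over the generic point of $S$, every dense open subset of $S$ contains almost all $s_{i}$. Also,
\[
\Gamma_{i} \subseteq \mathcal{Y}_{s_{i}} \quad \text{for almost all } i,
\]
as otherwise we could choose a point of $\Gamma^{*}$ outside $Y$.

\begin{claim}\label{dim}
$Y$ is of general type, and $\dim Y \geq 2$.
\end{claim}

\begin{proof}
By (b), $\mathcal{Y}$ dominates $X$. So $Y$ is of general type by Fact \ref{gt}(2). Its dimension is that of the fibers $\mathcal{Y}_{s_{i}}$, so it is at least $1$.

Suppose $Y$ is a curve. Then it has geometric genus at least $2$. Spreading out its normalization, we see that all fibers over some dense open subset of $S$ have the same geometric genus as $Y$. By flatness they also have the same degree. For almost all $i$, $\Gamma_{i}$ is contained in such a fiber, so is equal to it. By the Riemann--Hurwitz formula, the map from $C_{i}$ to the normalization of $\Gamma_{i}$ has degree at most $g-1$. So $\deg f_{i} \leq (g-1)\deg Y$ for almost all $i$, contradicting (a).
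\end{proof}

Put $n = g+1$, and let $\mathcal{Y}^{n}_{S}$ be the $n$-fold fiber product of $\mathcal{Y}$ over $S$. It is flat over $S$ with geometrically integral fibers, so it is a variety. Let
\[
q: \mathcal{Y}^{n}_{S} \longrightarrow \mathcal{V} = \mathcal{Y}^{n}_{S}/\mathfrak{S}_{n}
\]
be the quotient map. The generic fiber of $\mathcal{V} \to S$ becomes $\Sym^{n}Y$ over $k^{*}$, so it is of general type by Claim \ref{dim} and Fact \ref{sym}. By Lemma \ref{families}, there is a proper closed subset $W \subset \mathcal{V}$ containing all rational curves in the fibers over $S(k)$.

\begin{claim}\label{pencil}
For almost all $i$, $\Gamma_{i}^{n} \times \{s_{i}\} \subseteq q^{-1}(W)$.
\end{claim}

\begin{proof}
Take $i$ with $\Gamma_{i} \subseteq \mathcal{Y}_{s_{i}}$. Then $f_{i}$ induces a morphism $h: \Sym^{n}C_{i} \to \mathcal{V}_{s_{i}}$ with image $q(\Gamma_{i}^{n} \times \{s_{i}\})$. It has finite fibers, because $f_{i}$ does. By the Riemann--Roch theorem, every effective divisor of degree $g+1$ on $C_{i}$ moves in a pencil. So every point of $\Sym^{n}C_{i}$ lies on a rational curve. Since $h$ contracts no curve, its image is a union of rational curves in $\mathcal{V}_{s_{i}}$, and is contained in $W$.
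\end{proof}

Let $W^{*} \subseteq Y^{n}$ be the base change of $q^{-1}(W)$ along $\operatorname{Spec} k^{*} \to S$. The generic fiber of $\mathcal{Y}^{n}_{S} \to S$ is dense in $\mathcal{Y}^{n}_{S}$, so it is not contained in $q^{-1}(W)$. Therefore $W^{*}$ is a proper closed subset of $Y^{n}$. By Claim \ref{pencil} and \L o\'s's theorem, $W^{*}$ contains $(\Gamma^{*})^{n}$. But $\Gamma^{*}$ is dense in $Y$, so $(\Gamma^{*})^{n}$ is dense in $Y^{n}$. This is a contradiction.
\end{proof}

\section{Rational points}

\textit{Throughout this section}, $K$ is a finitely generated extension of $k$. We first turn (B) into a bound on heights, in the following concrete form.

\begin{lemma}\label{height}
Assume (B), and let $X \subseteq \PP^{m}_{K}$ be a projective variety of general type. There is a finite-dimensional $k$-subspace $V \subseteq K$ so that every point of $X(K)$ outside some proper closed subset of $X$ has homogeneous coordinates in $V$.
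\end{lemma}

\begin{proof}
We may assume $K \neq k$. Choose a finite extension $K'/K$ which is the function field of a smooth projective variety $B \subseteq \PP^{r}$ of general type, and let $e = \dim B$. By Fact \ref{gt}(3), the closure $\mathcal{X}$ of $X_{K'}$ in $\PP^{m} \times B$ is of general type. The intersection of $B$ with $e-1$ general hyperplanes is a smooth connected curve, whose genus $g$ does not depend on the hyperplanes. Apply (B) to this $g$ and to $\mathcal{X}$ in its Segre embedding, obtaining $Z$ and $N$. Let $Z_{0}$ be the image of the generic fiber of $Z$ under the finite map $X_{K'} \to X$. It is a proper closed subset of $X$.

Let $x \in X(K) \setminus Z_{0}$. It defines a rational map $B \dashrightarrow \PP^{m}$, given by sections $\sigma_{0}, \ldots, \sigma_{m}$ of a line bundle $M$ whose common zeros have codimension at least $2$. Over a dense open subset of $B$, the graph of this map avoids $Z$. A general curve section $C$ of $B$ meets this open set and misses the common zeros. So $c \mapsto (x(c), c)$ is a morphism $C \to \mathcal{X}$ whose image is not contained in $Z$, and therefore $M \cdot C \leq N$.

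Say $\sigma_{0} \neq 0$. We have shown that its divisor $D$ has degree at most $N$ in $\PP^{r}$. A projective variety of degree $\delta$ is cut out set-theoretically by forms of degree $\delta$. Applying this to the components of $D$ and multiplying, we find a form $F$ of degree $N$, not vanishing identically on $B$, whose divisor on $B$ is at least $D$. Then the $F\sigma_{j}/\sigma_{0}$ belong to $H^{0}(B, \mathcal{O}(N))$. Dividing by a fixed nonzero section identifies this space with a finite-dimensional $k$-subspace $V' \subseteq K'$, independent of $x$, in which $x$ has homogeneous coordinates.

It remains to descend to $K$. Let $\lambda_{1}, \ldots, \lambda_{l}$ be a basis of the $K$-linear maps $K' \to K$, and put $V = \sum_{j} \lambda_{j}(V')$. The coordinate vector just found is $c\tilde{x}$ for some $\tilde{x} \in K^{m+1}$ and some nonzero $c \in K'$. Choose $j$ with $\lambda_{j}(c) \neq 0$. Then $\lambda_{j}(c\tilde{x}) = \lambda_{j}(c)\tilde{x}$ represents $x$ and has entries in $V$.
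\end{proof}

To get constancy from this, we use two finiteness theorems. They are stated over $\mathbb{C}$ in the sources, but a counterexample to either would descend to a countable field.

\begin{fact}\label{rigid}
Let $P$ be a variety over an algebraically closed field $\Omega$ of characteristic zero.
\begin{enumerate}
\item (Kobayashi and Ochiai \cite{KO}) There are only finitely many dominant rational maps from $P$ to a given variety of general type.
\item (Maehara \cite{Mae}, Hacon and McKernan \cite{HM}) Only finitely many fields between $\Omega$ and $\Omega(P)$ are function fields of varieties of general type.
\end{enumerate}
\end{fact}

\begin{lemma}\label{descent}
Let $P$ be a variety over $k$.
\begin{enumerate}
\item If $T$ is of general type over $k$, every dominant rational map $P_{K} \dashrightarrow T_{K}$ is defined over $k$.
\item If $X$ is of general type over $K$ and there is a dominant rational map $P_{K} \dashrightarrow X$, then $X$ is birational over $K$ to $T_{K}$ for some variety $T$ over $k$.
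\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be an algebraic closure of $K$ and $E = k(P)$. The group $G = \Aut(\Omega/k)$ acts on $\Omega(P) = \operatorname{Frac}(\Omega \otimes_{k} E)$, fixing $E$.

We begin with an observation: if $G' \leq G$ has finite index, then $\Omega(P)^{G'} = E$. Every element of $\Omega \setminus k$ is transcendental over $k$, so has an infinite $G$-orbit; hence $\Omega^{G'} = k$. Now let $f \in \Omega(P)^{G'}$. The pairs $(a, b)$ with $a = fb$ form a nonzero $G'$-stable $\Omega$-subspace of $\Omega \otimes_{k} E^{2}$. Fix a $k$-basis of $E^{2}$, and take a nonzero vector of this subspace with minimal support, scaled to have a coordinate equal to $1$. By minimality it is fixed by $G'$, so it lies in $E^{2}$. Thus $f \in E$.

(1) The map corresponds to an $\Omega$-embedding $\iota: \Omega(T) \to \Omega(P)$. By Fact \ref{rigid}(1), $\iota$ has finitely many conjugates under $G$, so it commutes with a subgroup of finite index. By the observation, $\iota(k(T)) \subseteq E$.

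(2) View $L = K(X)$ as a subfield of $K(P)$. The group $G$ permutes the finitely many fields of Fact \ref{rigid}(2), so $\Omega L$ is stable under a subgroup $G'$ of finite index. Write $E = k(y)$ for a finite tuple $y$, and let $J$ be the ideal of polynomials over $\Omega L$ vanishing at $y$. Since $G'$ fixes $y$, it preserves $J$. So it fixes the coefficients of the reduced Gr\"obner basis of $J$, for any given monomial order. By the observation, these coefficients generate over $k$ a subfield $L_{0} \subseteq E \cap \Omega L$.

Because $J$ is generated by polynomials over $\Omega L_{0}$, the fields $\Omega L$ and $\Omega L_{0}(y) = \Omega(P)$ are linearly disjoint over $\Omega L_{0}$. The first is contained in the second, so $\Omega L = \Omega L_{0}$. Both $L$ and $KL_{0}$ lie in $K(P)$, which is linearly disjoint from $\Omega$ over $K$. So taking $\operatorname{Gal}(\Omega/K)$-invariants gives $L = KL_{0}$. Let $T$ be a variety with function field $L_{0}$. Since $L_{0} \subseteq E$ is linearly disjoint from $K$ over $k$, we get $K(T) = KL_{0} = K(X)$.
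\end{proof}

We can now assemble the proof of the main result.

\begin{proof}[Proof of Theorem \ref{main}]
The implication (R) $\Rightarrow$ (B) is Proposition \ref{bounded}.

(B) $\Rightarrow$ (BL). We may assume $X \subseteq \PP^{m}_{K}$ is projective. Take $V$ from Lemma \ref{height}, and regard $V^{m+1}$ as an affine space over $k$. Expanding the equations of $X$ in a $k$-basis of $K$, we see that the nonzero vectors representing points of $X$ are the $k$-points of a closed subset $P \subseteq V^{m+1} \setminus \{0\}$. For each irreducible closed $Q \subseteq P$, the linear map $K \otimes_{k} V \to K$ induces a rational map $u_{Q}: Q_{K} \dashrightarrow \PP^{m}_{K}$. It is defined at every point of $Q(k)$, which it sends to the point of $X$ that it represents. Since $Q(k)$ is dense in $Q_{K}$, $u_{Q}$ maps to $X$.

As $Q$ ranges over the components of $P$, the sets $u_{Q}(Q(k))$ cover $X(K)$ outside a proper closed subset. Since $X(K)$ is dense, some $u_{Q}$ is dominant. Lemma \ref{descent}(2) gives a birational map $\rho: T_{K} \dashrightarrow X$, and $T$ is necessarily of general type.

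It now suffices to show that $u_{Q}(Q(k)) \setminus \rho(T(k))$ is not dense, for every irreducible closed $Q \subseteq P$. We use induction on $\dim Q$. If $u_{Q}$ is not dominant, this is clear. Otherwise $v = \rho^{-1} \circ u_{Q}$ is defined over $k$, by Lemma \ref{descent}(1). So there is a dense open $O \subseteq Q_{K}$ so that for every $k$-point $a \in O$, we have $v(a) \in T(k)$ and $u_{Q}(a) = \rho(v(a))$. The $k$-points outside $O$ lie in a proper closed subset of $Q$, again by expanding equations in a $k$-basis of $K$. The induction hypothesis applies to the components of this subset.

(BL) $\Rightarrow$ (R). Let $X$ be projective and of general type over $k$, and let $K = k(t)$. The set $X(k)$ is dense in $X_{K}$, so (BL) gives a birational map $\rho: T_{K} \dashrightarrow X_{K}$. It is defined over $k$ by Lemma \ref{descent}(1). Hence $X(K) \setminus X(k)$ is not dense in $X_{K}$. In other words, some proper closed $W \subset X \times \PP^{1}$ contains the graph of every nonconstant $f: \PP^{1} \to X$. Precomposing $f$ with the automorphisms of $\PP^{1}$, we get $f(\PP^{1}) \times \PP^{1} \subseteq W$. So every rational curve lies in $\{x \in X : \{x\} \times \PP^{1} \subseteq W\}$, a proper closed subset of $X$.

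The last sentence of the theorem follows from Proposition \ref{lefschetz}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A rational curve is not of general type, so the geometric Lang conjecture gives (R) over $\mathbb{C}$. By Theorem \ref{main}, (B) and (BL) hold. The geometric Lang conjecture also passes from $\mathbb{C}$ to every algebraically closed field of characteristic zero (\cite[Corollary 3.6]{CFTTWY}). In both parts, let $U$ be the largest open subset, over the algebraic closure of the ground field, so that every subvariety meeting $U$ is of general type. It is dense, and being Galois invariant, it is defined over the ground field.

(1) We show by Noetherian induction on closed $W \subseteq X$ that the curves in $W$ of geometric genus at most $g$ which meet $U$ have bounded degree. We may assume $W$ is irreducible and meets $U$, so that $W$ is of general type. Applying (B) to the normalizations of the curves bounds the degrees of all those not contained in some proper closed subset of $W$, and the induction hypothesis handles the rest. If $X$ is a surface, only finitely many curves miss $U$.

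(2) We show by Noetherian induction on closed $W \subseteq X$ that $(U \cap W)(K)$ is covered by finitely many sets $\rho_{j}(T_{j}(k))$. We may assume $W$ is irreducible and $(U \cap W)(K)$ is dense in it. Then $W$ has a smooth $K$-point, so it is geometrically integral. Since it meets $U$, it is of general type. By (BL), a single set $\rho(T(k))$ covers $W(K)$ outside a proper closed subset of $W$, to which the induction hypothesis applies.
\end{proof}

\begin{example}
The exceptional sets in (B) and (BL) cannot be omitted. The Fermat quintic surface $X \subseteq \PP^{3}$ is of general type and contains a line. So there are morphisms $\PP^{1} \to X$ of every degree, and $X$ has infinitely many nonconstant points over $k(t)$. Thus ``all but finitely many'' in Fact \ref{mg} must be weakened to ``outside a proper closed subset'' already for constant surfaces.
\end{example}

\appendix
\section{Change of ground field}

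The geometric Lang conjecture is usually stated over $\mathbb{C}$. Since (R) involves curves of unbounded degree, it is not a first-order statement, so we check that the Lefschetz principle applies to it.

\begin{proposition}\label{lefschetz}
If (R) holds over $\mathbb{C}$, then it holds over $k$.
\end{proposition}

\begin{proof}
A projective variety over $k$ descends to a countable algebraically closed subfield $k_{0}$, which embeds in $\mathbb{C}$. Being of general type is unaffected by extension of the ground field. So it suffices to show, for $X \subseteq \PP^{m}$ over $k_{0}$ and $k_{1} \supseteq k_{0}$ algebraically closed, that the rational curves are dense in $X$ if and only if they are dense in $X_{k_{1}}$.

For $d \geq 1$, the points lying in the image of a morphism $\PP^{1} \to X$ of degree $d$ are defined by a single first-order formula over $k_{0}$, the same in $k_{0}$ as in $k_{1}$. By quantifier elimination, the closure of this set over $k_{1}$ is the base change of its closure $W_{d}$ over $k_{0}$. A form over $k_{1}$ vanishes on a closed set defined over $k_{0}$ if and only if its components with respect to a $k_{0}$-basis of $k_{1}$ do. So there is a form over $k_{1}$ vanishing on every $W_{d}$ but not on $X$ if and only if there is such a form over $k_{0}$.
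\end{proof}

\end{document}
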